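\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}[1]{\overline{G_0(#1)}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Faces of Cohen-Macaulay cones]{Faces of Cohen-Macaulay cones:\\ universality and undecidability}
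\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which convex cones occur as faces of Cohen-Macaulay cones. Over any algebraically closed field, a cone occurs for some Cohen-Macaulay singularity of a variety if and only if it is generated by a recursively enumerable set of lattice points and its closure contains no line. Every such cone occurs for a normal toric singularity. As a consequence, there is a fixed toric ring for which no algorithm decides whether a given numerical class has a multiple represented by a maximal Cohen-Macaulay module.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Cohen-Macaulay local domain, essentially of finite type over a field. Kurano \cite{Ku} showed that numerical equivalence turns the Grothendieck group of $R$ into a lattice $\G R$. Chan and Kurano \cite{CK} then introduced the \emph{Cohen-Macaulay cone}
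\[
C_{CM}(R)=\sum_{M:\,\mathrm{MCM}}\RR_{\ge0}[M]\subset \G R_\RR .
\]
A lattice point lies in this cone exactly when one of its positive multiples is the class of a maximal Cohen-Macaulay (MCM) module. To describe the cone is therefore to solve the existence problem for such modules, up to multiples.

The cone has full dimension and contains the interior of its closure \cite{CK}. Dao and Kurano \cite{DK} proved that the rank is positive at every nonzero point of the closure. They also computed the cone for isolated singularities $\xi\eta=f(x_1,x_2)$, where it is spanned by finitely many ideals. Chan and Kurano left open whether the cone is always closed, and Takahashi \cite{Ta} raised the question whether it is polyhedral. One might expect a combinatorial description at least for toric rings, which have only finitely many MCM modules of rank one \cite{BG}.

The boundary points that belong to a cone make up its proper faces. Our main result, Theorem~\ref{main}, classifies the faces that can occur. Fix an algebraically closed field of any characteristic.

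\begin{quote}
\emph{Up to a rational change of coordinates, the faces of Cohen-Macaulay cones at closed points of Cohen-Macaulay varieties are exactly the cones that are generated by a recursively enumerable set of lattice points and whose closure contains no line. All of them occur for normal toric singularities.}
\end{quote}

So the theorem of Dao and Kurano, together with the fact that modules can be listed by a machine, accounts for every restriction on the shape of a face. A face can be an open round cone, or a plane sector of transcendental slope. There is also a single toric ring for which membership in $C_{CM}(R)$ is undecidable, and for which the least rank of an MCM module on a given ray has no computable bound (Corollary~\ref{undec}).

The rings that we use are explicit. Take positive integers $a_1,\dots,a_m$ with sum $2b$, and grade
\[
A=k[x_1,\dots,x_m,\xi,\eta]/(\xi\eta-x_1\cdots x_m)
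\]
by $\deg x_i=a_i$ and $\deg\xi=\deg\eta=b$. Let $R_a$ be the local ring at the origin of the Segre product of $A$ and $k[s,t]$. For example, $a=(1,1)$ gives the cone over $\PP^1\times\PP^1\times\PP^1$, and the two ways of factoring $x_1x_2$ give the two edges of a face of its Cohen-Macaulay cone. Every cone in the classification is obtained by varying $a$.

In Section~\ref{scroll} we prove a sharp bound for the first Chern class of an MCM module over the cone on a rational normal scroll, and we settle the case of equality. In Section~\ref{mf} this is used to identify a face of $C_{CM}(R_a)$ with a cone of homogeneous matrix factorizations of $x_1\cdots x_m$. In Section~\ref{mono} we show that factorizations of this one monomial encode arbitrary configurations of subspaces. Section~\ref{idem} passes from configurations to finitely presented rings, and then to recursively enumerable sets by Matiyasevich's theorem. The pieces are assembled in Section~\ref{last}.

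The use of incidence configurations to prove universality goes back to von Staudt and Mn\"ev. It was applied to singularities of moduli spaces by Vakil \cite{Va}, and to moduli of toric vector bundles by Payne \cite{Pa}. K\"uhne and Yashfe \cite{KY} used it to prove undecidability for subspace arrangements. Our Lemma~\ref{staudt} is of this classical kind. The difficulty specific to $C_{CM}(R)$ is that it involves all MCM modules, graded or not, and records only their numerical classes. The configuration has to be recovered from such a class, and this is the purpose of Sections~\ref{scroll}--\ref{mono}.

\section{Notations and preliminary results}

Throughout, $k$ is an algebraically closed field. Modules are finitely generated, and representations are finite dimensional over $k$. We call a ring \emph{geometric} if it is the local ring of a closed point on an integral $k$-variety.

All cones are convex, contain $0$, and are generated by rational points. They need not be closed. Two cones are \emph{isomorphic} if a linear isomorphism between their spans, defined over $\QQ$, carries one onto the other. A subcone $F\subset C$ is a \emph{face} if $\alpha,\beta\in C$ and $\alpha+\beta\in F$ imply $\alpha,\beta\in F$. A face of a face is a face, and linear forms that are nonnegative on $C$ cut out faces. If $F$ is a face, then $F=C\cap\operatorname{span}F$, and $F$ is generated by those generators of $C$ that it contains. A cone is \emph{enumerable} if it is generated by a recursively enumerable set of lattice points. This property is preserved by isomorphisms.

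Let $R$ be a Noetherian local ring. For a bounded complex $\mathbb F$ of finite free modules with homology of finite length, put
\[
\chi_{\mathbb F}(M)=\sum_i(-1)^i\ell(H_i(\mathbb F\otimes M)).
\]
The group $\G R$ is the quotient of $G_0(R)$ by the common kernel of all the $\chi_{\mathbb F}$. Modules of finite length vanish in it when $\dim R>0$. Restriction of scalars along a finite local map respects numerical equivalence, and so does the rank when $R$ is a domain. We use three further facts.

\begin{itemize}
\item[(F1)] If $R$ is Cohen-Macaulay, it suffices to let $\mathbb F$ run over the resolutions of modules $G$ of finite length and finite projective dimension \cite[Proposition 2]{RS}. We then write $\chi(G,M)$. For $M$ MCM this equals $\ell(G\otimes M)$. These $G$ are the same for $R$ and $\widehat R$, so completion respects numerical equivalence.
\item[(F2)] If $R$ is geometric and Cohen-Macaulay, then $\G R$ is a lattice \cite[Theorem 3.1, Remark 3.5]{Ku}, and the rank is positive at every nonzero point of the closure of $C_{CM}(R)$ \cite[Theorem 3.1]{DK}.
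\item[(F3)] Let $A'=k[[t_1,t_2,\xi,\eta]]/(\xi\eta-g_1\cdots g_m)$, where $m\ge2$ and the $g_i$ are pairwise non-proportional linear forms in $t_1,t_2$. The classes of the ideals $(\eta,g_i)$ form a basis of $\G{A'}_\QQ$, and their sum is $m[A']$ \cite[Theorem 6.1 and its proof]{DK}. The resolution required there exists, since $A'$ has a small one.
\end{itemize}

The next lemma follows the method of Roberts and Srinivas \cite{RS}.

\begin{Lemma}\label{RS}
Let $(R,\mathfrak m)$ be a Noetherian local domain of positive dimension. Let $\pi:Y\to\spec R$ be a proper map that is an isomorphism over the punctured spectrum $U$, and let $C_0$ be its closed fibre.
\begin{enumerate}
\item The rule $\MM\mapsto[H^0(Y,\MM)]$ defines a homomorphism $\pi_*:G_0(Y)\to\G R$.
\item Let $\mathcal G$ be a perfect complex on $Y$, exact off $C_0$, whose class in $K_0(Y)$ is zero. Then there is a linear form on $\G R$ that takes the value $\chi(Y,\mathcal G\otimes^L\MM)$ on $\pi_*[\MM]$, for every coherent $\MM$.
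\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) holds because $H^i(Y,\MM)$ has finite length for $i>0$. The localization sequence
\[
K_1(U)\longrightarrow K_0(Y\text{ on }C_0)\longrightarrow K_0(Y)
\]
is exact, and it is compatible under pullback with the same sequence for $\spec R$ \cite[Theorem 7.4]{TT}. So $[\mathcal G]$ comes from $K_1(U)$, and hence it is the pullback of a class $[\mathbb F]\in K_0(\spec R\text{ on }\mathfrak m)$. By the projection formula, $\chi_{\mathbb F}$ is the required form.
\end{proof}

We now prove the easy half of the classification.

\begin{Proposition}\label{necessary}
Let $R$ be geometric and Cohen-Macaulay. Every face of $C_{CM}(R)$ is enumerable, and its closure contains no line.
\end{Proposition}

\begin{proof}
The second assertion follows from (F2). Choose modules $G_1,\dots,G_\rho$ as in (F1) such that the forms $\chi(G_i,-)$ are coordinates on $\G R_\QQ$, and choose a system of parameters of $R$. The ring and these data are defined over a finitely generated subfield $k_0$ of $k$.

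Let $k_1=k$ if $k$ has finite transcendence degree over its prime field. Otherwise let $k_1\supset k_0$ be an algebraically closed subfield of countably infinite transcendence degree. Then $k_1$ is isomorphic to a computable field, and every finitely generated extension of $k_0$ inside $k$ embeds in $k_1$ over $k_0$. Extension of the ground field preserves depth and length. So the set of vectors $(\ell(G_i\otimes M))_i$, with $M$ MCM, is the same over $k$ and over $k_1$.

Over $k_1$ we list all presentation matrices. Using Gr\"obner bases, we test whether the parameters form a regular sequence on the cokernel, and we compute the lengths. This enumerates the classes of MCM modules. To enumerate generators of a face, keep the classes that lie in its span, which is a fixed rational subspace.
\end{proof}

\begin{Lemma}\label{gor}
If $R$ is geometric and Cohen-Macaulay, there is a geometric Gorenstein ring $R'$ with $C_{CM}(R')\cong C_{CM}(R)$.
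\end{Lemma}

\begin{proof}
Let $I\subset R$ be an ideal isomorphic to $\omega_R$, and let $t$ be a variable. Put
\[
Q=R[t^2]_{(\mathfrak m,t^2)}\ \subset\ R'=Q\oplus IQt\ \subset\ S=Q\oplus Qt=R[t]_{(\mathfrak m,t)}.
\]
The ring $R'/t^2R'$ is the idealization $R\ltimes\omega_R$, so $R'$ is a geometric Gorenstein ring. Define $\alpha:G_0(R)\to G_0(R')$ and $\beta:G_0(R')\to G_0(R)$ by
\[
\alpha[M]=[M\otimes_RS],\qquad \beta[N]=[N/t^2N]-[0:_Nt^2].
\]
Both maps send MCM modules to MCM modules, and $\beta\alpha=2$. The map $\alpha_\QQ$ is onto, because $G_0(R)=G_0(R[t])$ maps onto $G_0(S)$ and $S$ is a finite extension of $R'$.

Both maps respect numerical equivalence. For $\beta$, tensor a test complex over $R$ with the Koszul complex of $t^2$ over $R'$. For $\alpha$, let $\mathbb F$ be a test complex over $R'$. Then $\mathbb F\otimes_{R'}S$ is a bounded complex of flat $R$-modules with homology of finite length, so it is perfect over $R$ and can be used as a test complex. Thus $\alpha$ induces the required isomorphism.
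\end{proof}

\section{On an extremal ray for rational normal scrolls}\label{scroll}

Let $\mathcal V=\OO(c_1)\oplus\dots\oplus\OO(c_l)$ on $\PP^1=\operatorname{Proj}k[s,t]$, with all $c_i>0$, and put $c=\sum c_i$. Let $T$ be the completion at the vertex of $\bigoplus_dH^0(\PP^1,\operatorname{Sym}^d\mathcal V)$. This is a normal Cohen-Macaulay domain of dimension $l+1$, with regular punctured spectrum $U$.

Let $Y\to\spec T$ be the resolution obtained by base change from $\spec_{\PP^1}\operatorname{Sym}\mathcal V$. It contracts the zero section $C_0\cong\PP^1$ and is an isomorphism over $U$. Put
\[
T(j)=H^0(Y,\OO(j)),\qquad L=T(c-1).
\]

If $l=1$, then $T$ is the $c$-th Veronese subring of $S=k[[s,t]]$, and $S=T(0)\oplus\dots\oplus T(c-1)$. An MCM module $M$ is a direct summand of $\operatorname{Hom}_T(S,M)$, which has depth two and is therefore free over $S$. So $M$ is a direct sum of modules $T(j)$ with $0\le j\le c-1$. This is Herzog's argument \cite{He}.

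If $l\ge2$, a general $h\in H^0(\mathcal V)$ vanishes nowhere. Then $\mathcal V'=\mathcal V/h\OO$ is again a sum of line bundles of positive degree, with the same total degree $c$. We denote the objects attached to $\mathcal V'$ by a prime. Thus $Y'$ is the divisor $h=0$ in $Y$. For $j\ge0$ we have $H^1(Y,\OO(j))=0$, so $T(j)/hT(j)=T'(j)$. By induction, $L$ is an MCM module of rank one.

For $l\ge2$ and a $T$-module $M$, extend $M|_U$ to a coherent sheaf $\MM$ on $Y$, and put
\[
\deg M=\deg\big((\det\MM)|_{C_0}\big).
\]
This does not depend on $\MM$, because $C_0$ has codimension at least two in $Y$.

\begin{Theorem}\label{scrollthm}
Let $l\ge2$. Then $\deg$ defines a linear form on $\G T$. If $M$ is an MCM module of rank $r$, then
\[
\deg M\le(c-1)r,
\]
with equality if and only if $M\cong L^{r}$.
\end{Theorem}

\begin{proof}
The Koszul resolution gives $[\OO_{C_0}]=\prod_i(1-[\OO(c_i)])$ in $K_0(Y)$. This product is already zero in $K_0(\PP^1)$. Since $\chi(Y,\OO_{C_0}\otimes^L\MM)=\deg M+\rank M$, the first assertion follows from Lemma~\ref{RS}. Clearly $\deg L=c-1$. We prove the rest by induction on $l$.

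Suppose $l=2$. Take $\MM$ reflexive. Then $\MM'=\MM/h\MM$ is torsion-free on the regular surface $Y'$. Write $M/hM=\bigoplus_{i=1}^rT'(j_i)$ with $0\le j_i\le c-1$, and put $\mathcal E=\bigoplus_i\OO_{Y'}(j_i)$. The sheaves $\mathcal E$ and $\MM'$ agree off $C_0$. Moreover $\mathcal E$ is generated by the elements of $M/hM$, and these are sections of $\MM'$. Hence $\mathcal E\subset\MM'$. Let $e\ge0$ be the length of $\MM'/\mathcal E$ at the generic point of $C_0$. As $C_0^2=-c$ on $Y'$, taking determinants gives
\[
\deg M=\sum_ij_i-ce\le(c-1)r .
\]

If equality holds, then all $j_i=c-1$ and $\MM'/\mathcal E$ has finite length. As $\mathcal E$ is locally free and $\MM'$ is torsion-free, we get $\MM'=\mathcal E$. So $\mathcal N=\MM(1-c)$ is a vector bundle on $Y$ that is trivial on $Y'$. Since $H^1(Y',\OO)=0$, the element $h$ acts surjectively on the finitely generated module $H^1(Y,\mathcal N)$, which therefore vanishes. Thus the trivialization lifts to $Y$, and $M\cong L^r$.

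Suppose $l\ge3$. The module $M$ is locally free on $U$, and $C_0$ has codimension at least two in $Y'$. So $M/hM$ is an MCM $T'$-module with the same rank and degree as $M$, and the inequality follows by induction.

If equality holds, then $M/hM\cong(L/hL)^r$. So the bundle $\mathcal N=M|_U\otimes\OO(1-c)$ is trivial on $U'$. We have $H^1(U',\OO)=0$, because $T'$ has depth at least three. The module $H^1(U,\mathcal N)$ has finite length by local duality. As before it vanishes, and the trivializing sections lift to $H^0(U,\mathcal N)=\operatorname{Hom}_T(L,M)$. They give a map $L^r\to M$ that is an isomorphism modulo $h$, and hence an isomorphism.
\end{proof}

\section{On faces given by matrix factorizations}\label{mf}

Let $m\ge2$, and let $a=(a_1,\dots,a_m)$ be positive integers with sum $2b$. Grade $k[x]=k[x_1,\dots,x_m]$ by $\deg x_i=a_i$, and put $W=x_1\cdots x_m$. A \emph{factorization of type $a$} is a pair $(\varphi,\psi)$ of $n\times n$ matrices over $k[x]$, with all entries homogeneous of degree $b$, such that
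\[
\varphi\psi=\psi\varphi=W\cdot1_n .
\]
Then $\det\varphi$ is a nonzero constant times a monomial $x^y$, and we call $y$ the \emph{exponent} of the factorization. It satisfies $0\le y_i\le n$ and $n=n(y):=a\cdot y/b$. Let $K(a)\subset\RR^m$ be the cone generated by all exponents.

Let $A=k[x,\xi,\eta]/(\xi\eta-W)$, with $\xi,\eta$ of degree $b$. Let $R_a$ be the localization at the origin of
\[
\bigoplus_{j\ge0}A_j\otimes k[s,t]_j .
\]
The latter is the degree zero part of $A[s,t]$ for a monomial grading. So it is a normal affine semigroup ring, and it is Cohen-Macaulay \cite{Ho}.

\begin{Theorem}\label{facethm}
Let $R$ be $R_a$ or its completion. Then $K(a)$ is isomorphic to a face of $C_{CM}(R)$.
\end{Theorem}

We first set up the proof. Put $z=\xi+\eta$ and $B=k[x,z]$. Then $A=B\oplus B\xi$ and $\xi^2-z\xi+W=0$. Apply Section~\ref{scroll} to $\mathcal V=\OO(b)\oplus\bigoplus_i\OO(a_i)$. We get $c=3b$ and
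\[
T(i)=\prod_jB_j\otimes k[s,t]_{j+i}\subset k[[x,z,s,t]],\qquad \widehat R=T\oplus T(b)\xi .
\]
Regarding the completion of an $R$-module $M$ as a $T$-module, put
\[
\theta(M)=(c-1)\rank_T\widehat M-\deg\widehat M .
\]
By (F1) and Theorem~\ref{scrollthm}, $\theta$ is a linear form on $\G R$ that is nonnegative on $C_{CM}(R)$. The face in the theorem will be $\theta=0$.

Let $Y^\circ=\spec_{\PP^1}\bigoplus_jA_j\otimes\OO(j)$. This is a bundle over $\PP^1$ with fibre $\spec A$. It is finite over $\spec_{\PP^1}\operatorname{Sym}\mathcal V$, so its base change $\pi:Y\to\spec R$ is proper and is an isomorphism over the punctured spectrum. A graded $A$-module $N$ gives a sheaf $\widetilde N=\bigoplus_jN_j\otimes\OO(j)$. Let $Z_i$ be the subvariety $\eta=x_i=0$. We use the same notation on $Y^\circ$ and on $Y$. Define a linear map $\kappa:\QQ^m\to\G R_\QQ$ by
\[
\kappa(y)=n(y)\,\pi_*[\OO_Y(c-1)]+\sum_iy_i\,\pi_*[\OO_{Z_i}].
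\]

\begin{Claim}\label{inj}
The map $\kappa$ is injective.
\end{Claim}

\begin{proof}
Let $Y_0\subset Y$ be the fibre over a point of $\PP^1$. It is a Cartier divisor, and it is the spectrum of the localization, or the completion, of $A$ at the origin. The ring $A'$ of (F3) is the quotient of $\widehat A$ by $m-2$ linear forms in the $x_i$, with $x_i\mapsto g_i$. These forms are a regular sequence on $\widehat A$ and on each $\widehat A/(\eta,x_i)$.

Let $G$ be an $A'$-module of finite length and finite projective dimension. It is a perfect complex on $Y_0$, with class zero in $K_0(Y_0)=\ZZ$. So its direct image on $Y$ is perfect and has class zero in $K_0(Y)$. The $Z_i$ are flat over $\PP^1$. Hence Lemma~\ref{RS} gives a linear form whose value on $\kappa(y)$ is
\[
\chi\Big(G,\ n(y)[A']+\sum_iy_i[A'/(\eta,g_i)]\Big).
\]
If $\kappa(y)=0$, the class in this formula therefore vanishes in $\G{A'}_\QQ$. Its rank gives $n(y)=0$, and then (F3) gives $y_1=\dots=y_m$. Since $a\cdot y=0$, we conclude that $y=0$.
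\end{proof}

Given a factorization $(\varphi,\psi)$ of size $n$, we follow Kn\"orrer \cite{Kn} and make $N=B^n\oplus B^n$ a graded $A$-module by letting
\begin{equation}\label{knorrer}
\xi=\begin{pmatrix}z&\varphi\\-\psi&0\end{pmatrix},\qquad
\eta=\begin{pmatrix}0&-\varphi\\ \psi&z\end{pmatrix}.
\end{equation}
Put $M_\varphi=H^0(Y,\widetilde N(c-1))$. Its completion is $L^{2n}$ as a $T$-module. So $M_\varphi$ is MCM and $\theta(M_\varphi)=0$.

\begin{Claim}\label{class}
If $(\varphi,\psi)$ has exponent $y$, then $[M_\varphi]=\kappa(y)$.
\end{Claim}

\begin{proof}
The second summand of $N$ generates the submodule $\varphi B^n\oplus B^n\cong A^n$. The quotient $N'=B^n/\varphi B^n$ is killed by $\eta$ and has length $y_i$ at the prime $(\eta,x_i)$.

We work in $G_0(Y^\circ)_\QQ$. Each $Z_i$ is a vector bundle over $\PP^1$. So $G_0(Z_i)$ is generated by $[\OO_{Z_i}]$ and the class $\zeta_i$ of a fibre. Hence $[\widetilde{N'}(c-1)]$ is $\sum y_i[\OO_{Z_i}]$ plus a combination of the $\zeta_i$. It remains to show that the $\zeta_i$ vanish.

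For $j\ne i$, the variable $x_j$ is a section of $\OO(-a_j)$ that cuts out $Z_i\cap Z_j$ on $Z_i$. So $[\OO_{Z_i\cap Z_j}]=-a_j\zeta_i$, and by symmetry $a_j\zeta_i=a_i\zeta_j$. In $G_0(A)$ we have $\sum_j[A/(\eta,x_j)]=[A/\eta A]=0$, so $\sum_j\zeta_j=0$. Therefore $2b\zeta_i=a_i\sum_j\zeta_j=0$.
\end{proof}

\begin{Claim}\label{degen}
If $M$ is an MCM $R$-module with $\theta(M)=0$, then $[M]=[M_\varphi]$ in $\G R$ for some factorization $(\varphi,\psi)$ of type $a$.
\end{Claim}

\begin{proof}
By Theorem~\ref{scrollthm}, $\widehat M\cong L^r$ over $T$. Since $\operatorname{End}_T(L)=T$, the action of $\widehat R$ is a map of $T$-algebras $\rho:\widehat R\to M_r(T)$. For $g\in T(b)$, the relation $(zs^b)(g\xi)=(zg)(s^b\xi)$ gives
\[
s^b\rho(g\xi)=g\,\rho(s^b\xi)
\]
as matrices over $k[[x,z,s,t]]$. Taking $g=t^b$, we see that $s^b$ divides $\rho(s^b\xi)$. So there is a matrix $\Theta$ with $\rho(g\xi)=g\Theta$ for all $g$, and
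\begin{equation}\label{Theta}
\Theta=\sum_{j\ge0}\Theta_j,\qquad \Theta_j\in M_r\big(B_{b+j}\otimes k[s,t]_j\big),\qquad \Theta^2-z\Theta+W=0 .
\end{equation}
Conversely, every matrix satisfying \eqref{Theta} makes $L^r$ an $\widehat R$-module.

Let $\tau$ be a variable, and let $\mathbb T$ be the $\mathfrak m_T$-adic completion of $T[\tau]$. Substituting $(\tau s,\tau t)$ for $(s,t)$ shows that $\sum_j\tau^j\Theta_j$ satisfies the same quadratic equation. So it makes $\mathbb M=(L\otimes_T\mathbb T)^r$ an $\widehat R[\tau]$-module, flat over $k[\tau]$. Let $\mathbb M_0$ and $\mathbb M_1=\widehat M$ be its fibres at $\tau=0$ and $\tau=1$.

For a test complex $\mathbb F$ over $R$, the homology modules of $\mathbb F\otimes\mathbb M$ are finitely generated over $\mathbb T$ and are killed by a power of $\mathfrak m_T$. So they are finitely generated over $k[\tau]$. The alternating sum of their ranks is the value of $\chi_{\mathbb F}$ on every fibre. Hence $\chi_{\mathbb F}(M)=\chi_{\mathbb F}(\mathbb M_0)$.

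The module $\mathbb M_0$ is defined by $\Theta_0$. Write $\Theta_0=ze+\Theta'$, with $e\in M_r(k)$ and $\Theta'\in M_r(k[x]_b)$. Comparing powers of $z$ in the quadratic equation gives
\[
e^2=e,\qquad e\Theta'+\Theta'e=\Theta',\qquad \Theta'^2=-W .
\]
In a basis that diagonalizes $e$, the diagonal blocks of $\Theta'$ vanish. Call the other two blocks $\varphi$ and $-\psi$. Both $\varphi\psi$ and $\psi\varphi$ are $W$ times an identity matrix, so the blocks are square. Thus $\Theta_0$ is the first matrix in \eqref{knorrer}, and $\mathbb M_0$ is the completion of $M_\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{facethm}]
By Claims~\ref{class} and~\ref{degen}, the face $\theta=0$ is $\kappa(K(a))$. By Claim~\ref{inj}, it is isomorphic to $K(a)$.
\end{proof}

\section{On factorizations of a monomial}\label{mono}

A \emph{configuration} $\Gamma$ consists of a finite set $X=X_1\sqcup\dots\sqcup X_N$ with $N\ge2$, and a set $\mathcal R$ of ordered pairs $(v,w)$ whose members lie in different parts $X_\alpha$. A \emph{representation} of $\Gamma$ is a vector space $V$ with idempotents $\varepsilon_v$, for $v\in X$, such that:
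\begin{itemize}
\item for each $\alpha$, the $\varepsilon_v$ with $v\in X_\alpha$ are orthogonal and have sum $1$;
\item $\varepsilon_v\varepsilon_w=0$ for $(v,w)\in\mathcal R$.
\end{itemize}
Let $D(\Gamma)$ be the cone generated by the vectors $(\dim V,(\rank\varepsilon_v)_{v\in X})$.

\begin{Theorem}\label{confthm}
For every configuration $\Gamma$ there is an $a$ such that $D(\Gamma)$ is isomorphic to a face of $K(a)$.
\end{Theorem}

The proof passes through an intermediate cone. Let $I$ be a finite set, let $P,Q\subset I\times I$, and let $p_i,q_i$ ($i\in I$) be variables. Call a square matrix $\Phi$ \emph{admissible} if
\[
\Phi=\sum_{i,j}\Phi_{ij}\,p_iq_j,\qquad \Phi^{-1}=\sum_{i,j}\Psi_{ij}\,p_i^{-1}q_j^{-1},
\]
where $\Phi_{ij}$ and $\Psi_{ij}$ are matrices over $k$, with $\Phi_{ij}=0$ for $(i,j)\notin P$ and $\Psi_{ij}=0$ for $(i,j)\notin Q$. Then $\det\Phi$ is a constant times a monomial $p^\mu q^\nu$. Let $K(P,Q)$ be the cone generated by these exponents $(\mu,\nu)$.

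\begin{Lemma}\label{weights}
The cone $K(P,Q)$ is isomorphic to a face of some $K(a)$.
\end{Lemma}

\begin{proof}
Let $\Xi\subset\RR^I\times\RR^I$ be the subspace $\sum\mu_i=\sum\nu_j$, and write $\sigma$ for this common sum. Let $\lambda:\Xi\to\RR^m$ be the injective linear map whose first coordinate is $\sigma$, whose second coordinate is $0$, and whose other coordinates are
\begin{gather*}
\mu_i,\quad \nu_i,\quad \sigma-\mu_i,\quad \sigma-\nu_i\qquad(i\in I),\\
\sigma-\mu_i-\nu_j\quad((i,j)\notin P),\qquad \mu_i+\nu_j\quad((i,j)\notin Q).
\end{gather*}
Let $\lambda_{ij}$ be the image of the exponent of $p_iq_j$. Put $\one=(1,\dots,1)$ and $H=\lambda(\Xi)\oplus\RR\one$.

Consider a point $\gamma\in H\cap\NN^m$ with $\gamma_1+\gamma_2=1$. If $\gamma_1=1$, then $\gamma=\lambda(\mu,\nu)$ with $\sigma=1$. If $\gamma_2=1$, then $\gamma=\one-\lambda(\mu,\nu)$ with $\sigma=1$. In both cases the first row of coordinates forces $\mu$ and $\nu$ to be standard basis vectors. The second row then shows that these points are exactly
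\begin{equation}\label{points}
\lambda_{ij}\quad((i,j)\in P),\qquad \one-\lambda_{ij}\quad((i,j)\in Q).
\end{equation}

Let $\mathcal A$ be the rational affine space of those $a\in\RR^m$ that satisfy $a\cdot\gamma=\gamma_1+\gamma_2$ on $H$. It contains a vector with positive entries. Indeed, some combination of $\lambda_3,\dots,\lambda_m$ with all coefficients positive is a multiple of $\sigma$, since the forms in the first row can cancel every $\mu_i$ and $\nu_i$. On $H$, the same combination of $\gamma_3,\dots,\gamma_m$ is then a combination of $\gamma_1$ and $\gamma_2$. Adding a small positive multiple of this relation to $(1,1,0,\dots,0)$ gives the desired vector.

For $a$ in a small neighbourhood of that vector, the solutions $\gamma\in\NN^m$ of $a\cdot\gamma=1$ lie in one finite set. If $\gamma\notin H$, then $a\mapsto a\cdot\gamma$ is not constant on $\mathcal A$. So there is a positive rational $a\in\mathcal A$ for which the solutions are exactly the points \eqref{points}. Note that $a\cdot\one=2$. Multiply $a$ by a common denominator $b$. Then $\sum a_i=2b$, and \eqref{points} lists the exponents of all monomials of degree $b$.

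The equations $y_1=n(y)$ and $y_2=0$ define a face of $K(a)$. For a factorization on this face, $\det\psi$ is prime to $x_1$, so $x_1$ divides $\varphi=W\psi^{-1}$. Likewise $x_2$ divides $\psi$. Hence
\[
\varphi=\sum_{(i,j)\in P}\Phi_{ij}\,x^{\lambda_{ij}},\qquad \psi=W\sum_{(i,j)\in Q}\Psi_{ij}\,x^{-\lambda_{ij}} .
\]
The substitution $p^\mu q^\nu\mapsto x^{\lambda(\mu,\nu)}$ is an injective map of Laurent polynomial rings. It therefore gives a bijection between admissible matrices and factorizations on the face. So the face is $\lambda(K(P,Q))$.
\end{proof}

Multiplying by a constant matrix, we may assume that an admissible $\Phi$ is the identity when all $p_i=q_j=1$. We do so from now on, and put
\[
e_i=\sum_j\Phi_{ij},\qquad f_j=\sum_i\Phi_{ij}.
\]

\begin{Lemma}\label{sandwich}
The $e_i$ are orthogonal idempotents with sum $1$, and $\rank e_i=\mu_i$. The same holds for the $f_j$, with $\rank f_j=\nu_j$. Moreover, allowing $i=i'$ and $j=j'$,
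\begin{align*}
e_if_je_{i'}&=0\quad\text{if }\Phi_{ij}=\Phi_{i'j}=0\text{ or }\Psi_{ij}=\Psi_{i'j}=0,\\
f_je_if_{j'}&=0\quad\text{if }\Phi_{ij}=\Phi_{ij'}=0\text{ or }\Psi_{ij}=\Psi_{ij'}=0.
\end{align*}
\end{Lemma}

\begin{proof}
Put $e_i'=\sum_j\Psi_{ij}$. Setting all $q_j=1$ gives $(\sum p_ie_i)(\sum p_i^{-1}e_i')=1$, so $e_ie_l'=0$ for $i\ne l$. Since $\sum e_i=\sum e_i'=1$, we get $e_i=e_ie_i'=e_i'$. This proves the assertions on the $e_i$. The $f_j$ are treated in the same way.

We may exchange $p$ and $q$, and we may exchange the $\Phi_{ij}$ and the $\Psi_{ij}$. So it suffices to treat the case $\Psi_{ij}=\Psi_{i'j}=0$. Let $J=\{i,i'\}$, $e=\sum_{l\in J}e_l$, $f=f_j$ and $g=\sum_{l\in J}\Phi_{lj}$. Set $p_l=p$ for $l\in J$, set $q_j=q$, and set the other variables equal to $1$. Then
\begin{align*}
\Phi&=1+(p-1)e+(q-1)f+(p-1)(q-1)g,\\
\Phi^{-1}&=1+(p^{-1}-1)e+(q^{-1}-1)f .
\end{align*}
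Applying $\partial_p\partial_q$ to $\Phi\Phi^{-1}=1$ at $p=q=1$ gives $g=ef+fe$. The coefficient of $p^{-1}q$ gives $(f-g)e=0$. Together these say that $efe=0$. Hence $e_ife_{i'}=e_i(efe)e_{i'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{confthm}]
Take $I=\{0\}\sqcup X$. Let $P$ consist of the pairs $(i,j)$ with $i=0$, $j=0$ or $i=j$. Let $Q$ be the complement in $I\times I$ of
\[
\{(w,v)\in X\times X\mid v,w\text{ lie in the same }X_\alpha,\text{ or }(v,w)\in\mathcal R\}.
\]
By Lemma~\ref{weights}, it suffices to show that $\{(\mu,\mu)\mid\mu\in D(\Gamma)\}$ is a face of $K(P,Q)$.

\smallskip
\emph{Step 1: the face.} Let $\Phi$ be admissible. For $u,v,w\in X$, Lemma~\ref{sandwich} gives:
\begin{itemize}
\item[(a)] $e_vf_ue_w=0$ if $u\notin\{v,w\}$;
\item[(b)] $e_vf_ue_w=0$ if $u,v,w$ lie in the same $X_\alpha$;
\item[(c)] $e_vf_ve_w=e_wf_ve_v=0$ if $(v,w)\in\mathcal R$.
\end{itemize}
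Statements (a) and (b) also hold with $e$ and $f$ exchanged. Since $f_0=1-\sum_uf_u$, we obtain
\begin{equation}\label{e0e}
e_vf_0e_w=e_ve_w\qquad(v,w\in X_\alpha).
\end{equation}

Put $V=\im f_0$ and $\varepsilon_v=f_0e_vf_0\in\operatorname{End}V$. By \eqref{e0e}, the $\varepsilon_v$ with $v\in X_\alpha$ are orthogonal idempotents. Also $e_v\varepsilon_ve_v=e_v$, so $\rank\varepsilon_v=\mu_v$. Together with the symmetric statement, this gives
\[
\sum_{v\in X_\alpha}\mu_v\le\nu_0,\qquad \sum_{v\in X_\alpha}\nu_v\le\mu_0\qquad(1\le\alpha\le N).
\]
Let $F$ be the face of $K(P,Q)$ on which all of these are equalities. In Steps 2--4 we assume that the exponent of $\Phi$ lies in $F$. Then $\sum_{v\in X_\alpha}\varepsilon_v=1_V$ for every $\alpha$.

\smallskip
\emph{Step 2: an invariant subspace.} The transpose of an admissible matrix is admissible, so we cannot expect $\varepsilon_v\varepsilon_w=0$ rather than $\varepsilon_w\varepsilon_v=0$. We shall separate these two behaviours. Put $E_\alpha=\sum_{v\in X_\alpha}e_v$ and $F_\alpha=\sum_{v\in X_\alpha}f_v$. For $\alpha\ne\beta$, define endomorphisms of $V$ by
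\[
S_{\alpha\beta}=-f_0E_\alpha F_\alpha E_\beta f_0,\qquad S'_{\alpha\beta}=-f_0E_\alpha F_\beta E_\beta f_0 .
\]
By (a), $0=E_\alpha E_\beta=E_\alpha(f_0+F_\alpha+F_\beta)E_\beta$. Hence
\begin{equation}\label{sum1}
S_{\alpha\beta}+S'_{\alpha\beta}=f_0E_\alpha f_0E_\beta f_0=1_V .
\end{equation}
For $v\in X_\alpha$ and $\beta,\gamma\ne\alpha$, equation \eqref{e0e} and (a) give
\begin{equation}\label{eS}
\varepsilon_vS_{\alpha\beta}=-f_0e_vf_vE_\beta f_0,\qquad S'_{\gamma\alpha}\varepsilon_v=-f_0E_\gamma f_ve_vf_0 .
\end{equation}
Multiplying these and using $f_ve_vf_0e_vf_v=f_ve_vf_v=0$, we find
\begin{equation}\label{SeS}
S'_{\gamma\alpha}\,\varepsilon_v\,S_{\alpha\beta}=0 .
\end{equation}
Summing over $v\in X_\alpha$ and using \eqref{sum1} gives
\[
\im S_{\alpha\beta}\subset\ker S'_{\gamma\alpha}\subset\im S_{\gamma\alpha}.
\]
The case $\gamma=\beta$ shows that $\im S_{\alpha\beta}=\ker S'_{\beta\alpha}=\im S_{\beta\alpha}$. The general case then shows that this space is the same for any two pairs that share an index. So all the spaces $\im S_{\alpha\beta}$ and $\ker S'_{\alpha\beta}$ equal one subspace $V^+$ of $V$.

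By \eqref{SeS}, $V^+$ is stable under every $\varepsilon_v$. By \eqref{sum1}, each $S_{\alpha\beta}$ is the identity on $V^+$, and each $S'_{\alpha\beta}$ induces the identity on $V/V^+$.

\smallskip
\emph{Step 3: a representation.} Let $(v,w)\in\mathcal R$, with $v\in X_\alpha$ and $w\in X_\beta$. By \eqref{eS}, \eqref{e0e} and (c),
\[
\varepsilon_vS_{\alpha\beta}\varepsilon_w=-f_0e_vf_ve_wf_0=0,\qquad
\varepsilon_wS'_{\beta\alpha}\varepsilon_v=-f_0e_wf_ve_vf_0=0 .
\]
So $\varepsilon_v\varepsilon_w=0$ on $V^+$, and $\varepsilon_w\varepsilon_v=0$ on $V/V^+$. Therefore $V^+\oplus(V/V^+)^*$, with the transposed operators on the second summand, is a representation of $\Gamma$. Its vector is $(\nu_0,(\mu_v)_v)$.

\smallskip
\emph{Step 4: $\mu=\nu$.} Let $v\in X_\alpha$ and $\beta\neq\alpha$. Add the ranks of $\varepsilon_v$ on $V^+$ and on $V/V^+$. By \eqref{eS},
\[
\mu_v=\rank(\varepsilon_vS_{\alpha\beta})+\rank(S'_{\beta\alpha}\varepsilon_v)\le\rank(e_vf_v)+\rank(f_ve_v)\le\nu_v .
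\]
The last inequality holds because $\im(f_ve_v)\subset\im f_v\cap\ker e_v$, by (b). We have not used (c) here, so the opposite inequality holds by symmetry. Then $\mu_0=\nu_0$ as well. With Step 3, this shows that $F\subset\{(\mu,\mu)\mid\mu\in D(\Gamma)\}$.

\smallskip
\emph{Step 5: the converse.} Let $(V,\varepsilon_v)$ be any representation of $\Gamma$. Put $V_0=V$ and $V_v=\im\varepsilon_v$. Let $\iota:\bigoplus_{v\in X}V_v\to V$ be the sum of the inclusions, and let $\varpi=(\varepsilon_v)_v:V\to\bigoplus_{v\in X}V_v$. On $V_0\oplus\bigoplus_vV_v$ we have mutually inverse operators
\[
\delta=\begin{pmatrix}\iota\varpi-1&\iota\\ \varpi&1\end{pmatrix},\qquad
\delta^{-1}=\begin{pmatrix}-1&\iota\\ \varpi&1-\varpi\iota\end{pmatrix}.
\]
The $(i,j)$ block of $\delta$ vanishes for $(i,j)\notin P$. The $(v,w)$ block of $\varpi\iota$ is $\varepsilon_v|_{V_w}$, so the $(v,w)$ block of $\delta^{-1}$ vanishes for $(w,v)\notin Q$.

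Let $\Delta(p)$ act on $V_i$ by the scalar $p_i$. Then $\Delta(p)\,\delta\,\Delta(q)$ is admissible. Its exponent is $(\mu,\mu)$ with $\mu_i=\dim V_i$, and this lies in $F$.
\end{proof}

\section{On the ranks of idempotents}\label{idem}

Let $\Lambda$ be a finitely presented associative ring with chosen idempotents $u_1,\dots,u_d$. Let $D(\Lambda)$ be the cone generated by the vectors
\[
(\dim U,\rank u_1,\dots,\rank u_d),
\]
where $U$ runs over the representations of $\Lambda$. The following lemma is von Staudt's construction with matrices as coordinates. We include the proof because we need to know the dimensions of all the auxiliary subspaces.

\begin{Lemma}\label{staudt}
There is a configuration $\Gamma$ with $D(\Gamma)\cong D(\Lambda)$.
\end{Lemma}

\begin{proof}
After adding auxiliary unknowns, the relations of $\Lambda$ can be replaced by finitely many equations
\begin{equation}\label{collinear}
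Z=B+(C-B)X,
\end{equation}
where each letter is an unknown operator or one of the constants $0,1$. Indeed, \eqref{collinear} includes $Z=CX$ and $Z=1-X$. To obtain sums, adjoin an unknown $\gamma$ together with inverses of $\gamma$ and $1-\gamma$. This can always be satisfied by a scalar $\gamma$. Then $B'+C'$ is given by \eqref{collinear} with $B=B'(1-\gamma)^{-1}$, $C=C'\gamma^{-1}$ and $X=\gamma$. Let $\mathcal U$ be the finite set of unknowns and constants. We include in it $u_i$ and $\bar u_i=1-u_i$.

We shall name finitely many subspaces of a space $V$ and impose conditions of two kinds. The first kind says that certain named subspaces form a direct sum decomposition of $V$; each name occurs in at least one such decomposition. The second kind says that a named subspace lies in the sum of some members of one of these decompositions.

Such conditions define a configuration, with one part $X_\alpha$ for each decomposition. For $J\subset X_\alpha$, the inclusion $\im\varepsilon_w\subset\bigoplus_{v\in J}\im\varepsilon_v$ means that $\varepsilon_v\varepsilon_w=0$ for $v\in X_\alpha\setminus J$. Two occurrences of one name are identified by two inclusions. By listing each decomposition twice, we can always take $w\notin X_\alpha$.

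Name $U_0,U_1,U_2,U_3$, and require any three of them to decompose $V$. Then $V\cong U\oplus U\oplus U$, with $U_0,U_1,U_2$ as the summands and $U_3$ as the diagonal. For $X,Y\in\mathcal U$, name a subspace $P_{X,Y}$ with $V=P_{X,Y}\oplus U_1\oplus U_2$. Require
\begin{gather*}
P_{0,0}=U_0,\qquad P_{1,1}=U_3,\qquad P_{X,X}\subset U_0+U_3,\\
P_{X,Y}\subset P_{X,X}+U_2,\qquad P_{X,Y}\subset P_{Y,Y}+U_1 .
\end{gather*}
This amounts to assigning an operator on $U$ to each unknown, with
\[
P_{X,Y}=\{(w,Xw,Yw)\mid w\in U\}.
\]

For each equation \eqref{collinear}, name a complement $H$ of $U_2$, and require it to contain $P_{0,B}$, $P_{1,C}$ and $P_{X,Z}$. The first two inclusions force
\[
H=\{(w_0,w_1,w_2)\mid w_2=Bw_0+(C-B)w_1\},
\]
and then the third is equivalent to \eqref{collinear}.

Finally, name $K_i,K_i'\subset U_0$ with $K_i\subset P_{u_i,0}$, $K_i'\subset P_{\bar u_i,0}$ and $V=K_i\oplus K_i'\oplus U_1\oplus U_2$. This forces $K_i=\ker u_i$ and $K_i'=\im u_i$.

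Thus every representation of $\Gamma$ gives a representation of $\Lambda$ on $U$, and every representation of $\Lambda$ arises in this way. With $n=\dim U$, the dimensions that occur are $n$, $2n$, $3n$, $\rank u_i$ and $n-\rank u_i$. They form an injective linear function of $(n,\rank u_1,\dots,\rank u_d)$.
\end{proof}

\begin{Theorem}\label{algthm}
Let $C$ be an enumerable cone whose closure contains no line. Then $C\cong D(\Lambda)$ for some finitely presented ring $\Lambda$ with chosen idempotents.
\end{Theorem}

\begin{proof}
For $C=0$ take the zero ring. Otherwise let $C\subset\RR^{d+1}$. Choose independent integral linear forms $\lambda_0,\dots,\lambda_d$ that are positive on $C\setminus\{0\}$, and use $\sum_i\lambda_i,\lambda_1,\dots,\lambda_d$ as coordinates. Then $C$ is generated by a recursively enumerable set $S$ of tuples $(N_0,\dots,N_d)$ of positive integers with $N_i\le N_0$.

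Every recursively enumerable set is Diophantine, by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}. Divide a defining equation of $S$ by a suitable monomial. We obtain $l\ge d$ and a polynomial $P=\sum_\mu c_\mu x^\mu\in\ZZ[x_0,\dots,x_l]$ such that $S$ is the projection of the set of solutions, in positive integers, of
\begin{equation}\label{dioph}
P(1/N_0,\dots,1/N_l)=0 .
\end{equation}
Fix $h_0\ge\max(1,\deg P)$. The integers $N_j$ will appear as sizes of Jordan blocks.

Two kinds of conditions on operators can be imposed by finitely many auxiliary generators and relations. First, for block matrices $F$ and $G$, the equality $\rank F=\rank G$ is imposed by $F=AGB$ and $G=A'FB'$. Using block diagonal matrices, we can impose any integral linear relation among ranks.

Second, we can require an operator $X$ to be nilpotent. Fix an integer $q\ge2$ that is nonzero in $k$. Let $J(X)$ be the $q\times q$ block matrix with identities just below the diagonal, $X$ in the upper right corner, and zeros elsewhere. Require $J(X)$ to be conjugate to a block triangular matrix with all diagonal blocks equal to $X$. The characteristic polynomial of $X$ then satisfies $\chi(t^q)=\chi(t)^q$. Counting distinct nonzero roots shows that $X$ is nilpotent. Conversely, every nilpotent $X$ satisfies the condition, because $k[t]/(t^{qN})$ is filtered by $q$ copies of $k[t]/(t^N)$.

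The main generators of $\Lambda$ are idempotents $u_1,\dots,u_d$ and pairs $(X_{jh},Y_{jh})$ for $0\le j\le l$ and $0\le h\le h_0$. Put
\[
e_{jh}=1-Y_{jh}X_{jh},\qquad e^\mu=\prod_{j=0}^l\prod_{h=1}^{\mu_j}e_{jh}.
\]
We impose the following conditions.
\begin{enumerate}
\item $X_{jh}Y_{jh}X_{jh}=X_{jh}$, so that $e_{jh}$ is a projection onto $\ker X_{jh}$. Different pairs commute with each other and with the $u_i$.
\item $\sum_\mu c_\mu\rank e^\mu=0$, and $\rank(e_{i1}u_i)=\rank e_{01}$ for $1\le i\le d$. The auxiliary generators used here commute with all the pairs $(X_{j0},Y_{j0})$.
\item $\rank(X_{j0}-X_{jh})=\rank X_{j0}=\rank X_{jh}$ for $h\ge1$.
\item Every $X_{jh}$ is nilpotent.
\end{enumerate}
We shall use the following count. On $k[X,X']/(X^N,X'^{N'})$,
\begin{equation}\label{jordan}
\dim\ker X=N',\quad \dim\ker X'=N,\quad \dim\ker(X-X')=\min(N,N').
\end{equation}

Suppose that $(N_0,\dots,N_l)$ solves \eqref{dioph}. Put $U=k^{N_0}\otimes\bigotimes_{j,h}k^{N_j}$. Let $u_i$ be a projection of rank $N_i$ on the first factor. On the factor $(j,h)$, let $X_{jh}$ be a nilpotent Jordan block and $Y_{jh}$ its transpose. Then (1) and (4) hold, and (3) follows from \eqref{jordan}. We also have
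\begin{equation}\label{density}
\rank e^\mu=\dim U\cdot\prod_jN_j^{-\mu_j},\qquad \rank(e_{i1}u_i)=N_i^{-1}\rank u_i .
\end{equation}
So the equalities in (2) hold. They already hold on the product of the factors other than the $(j,0)$, and we choose the auxiliary operators there. Hence $C\subset D(\Lambda)$.

Conversely, let $U$ be any representation. Let $\Lambda_1$ be the subring generated by the main generators. Let $\Lambda_2$ be generated by $\Lambda_1$ and the auxiliary generators of (2). Take a composition series of $U$ over $k\otimes\Lambda_2$, and refine it to one over $k\otimes\Lambda_1$. Call their factors \emph{coarse} and \emph{fine}, respectively.

Since $k$ is algebraically closed, a fine factor is a tensor product of simple modules, one for each pair $(X_{jh},Y_{jh})$ and one for the $u_i$. By (4) and \eqref{jordan}, on a fine factor we have
\[
\dim\ker(X_{j0}-X_{jh})\le\dim\ker X_{j0},\qquad \dim\ker(X_{j0}-X_{jh})\le\dim\ker X_{jh}.
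\]
Both are equalities only if all Jordan blocks of $X_{j0}$ and $X_{jh}$ have one common size. The right sides are ranks of idempotents, so they are additive along the series. The left side on $U$ is at most its sum over the factors. So (3) forces equality on every fine factor. Thus each fine factor has integers $N_j$ such that, for every $h$, all Jordan blocks of $X_{jh}$ have size $N_j$. In particular, \eqref{density} holds on it.

The pair $(X_{j0},Y_{j0})$ commutes with all other generators of $\Lambda_2$. So a coarse factor is a direct sum of copies of one simple module for this pair. Hence the $N_j$ are the same for all fine factors of a coarse factor, and \eqref{density} holds on the coarse factor by additivity.

Condition (2) also holds on the coarse factor, because it is given by relations in $\Lambda_2$. It now says that \eqref{dioph} holds and that $\rank u_i$ is $N_i/N_0$ times the dimension. So the vector of every coarse factor is a positive multiple of an element of $S$. Summing over the coarse factors, we get $D(\Lambda)\subset C$.
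\end{proof}

\section{The classification of faces and some explicit examples}\label{last}

\begin{Theorem}\label{main}
Let $k$ be an algebraically closed field, and let $C\subset\RR^n$ be a cone. The following are equivalent.
\begin{enumerate}
\item $C$ is generated by a recursively enumerable subset of $\ZZ^n$, and its closure contains no line.
\item $C$ is isomorphic to a face of $C_{CM}(R)$ for a geometric Cohen-Macaulay ring $R$.
\item $C$ is isomorphic to a face of $C_{CM}(R)$ for a geometric Gorenstein ring $R$.
\item $C$ is isomorphic to a face of $C_{CM}(R_a)$ for one of the normal toric rings $R_a$.
\end{enumerate}
In (4), one can choose $a$ so that $C$ is also isomorphic to a face of $C_{CM}(\widehat{R_a})$.
\end{Theorem}

\begin{proof}
Assume (1). By Theorem~\ref{algthm} and Lemma~\ref{staudt}, $C\cong D(\Gamma)$ for some configuration $\Gamma$. By Theorem~\ref{confthm}, this is isomorphic to a face of some $K(a)$. By Theorem~\ref{facethm}, $K(a)$ is isomorphic to a face of $C_{CM}(R_a)$ and to a face of $C_{CM}(\widehat{R_a})$. This proves (4) and the last assertion.

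Lemma~\ref{gor} gives $(4)\Rightarrow(3)$, and $(3)\Rightarrow(2)$ is trivial. Proposition~\ref{necessary} gives $(2)\Rightarrow(1)$.
\end{proof}

Dao and Kurano proved that the MCM modules of a given rank have only finitely many classes in $\G R$ \cite[Theorem 3.3]{DK}. When the rank is allowed to vary, we obtain the following.

\begin{Corollary}\label{undec}
Let $S\subset\NN$ be an infinite recursively enumerable set. There are a normal toric ring $R=R_a$ and classes $\alpha_0,\alpha_1,\alpha_2\in\G R$ with this property: for $j\in\NN$, some positive multiple of
\[
\alpha(j)=\alpha_0+j\alpha_1+j^2\alpha_2
\]
is the class of an MCM module if and only if $j\in S$.

If $S$ is not recursive, then membership of lattice points in $C_{CM}(R)$ is undecidable. Moreover, the least rank of a nonzero MCM module on the ray of $\alpha(j)$, for $j\in S$, is not bounded by any computable function of $j$.
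\end{Corollary}

\begin{proof}
Let $C\subset\RR^3$ be generated by the points $(1,i,i^2)$ with $i\in S$. It spans $\RR^3$ and lies in the positive orthant. For each $j$ there is a linear form with value $(i-j)^2$ on $(1,i,i^2)$. So $(1,j,j^2)\in C$ if and only if $j\in S$.

Realize $C$ as a face $F$ of $C_{CM}(R_a)$, as in the proof of Theorem~\ref{main}. Let $\alpha_0,\alpha_1,\alpha_2$ be the images of the standard basis, multiplied by a common denominator. Since $F=C_{CM}(R_a)\cap\operatorname{span}F$, we have $\alpha(j)\in C_{CM}(R_a)$ if and only if $j\in S$. A rational point of the cone is a nonnegative rational combination of classes of MCM modules. This proves the first two assertions.

By Section~\ref{mf}, the classes of MCM modules of rank $n$ with $\theta=0$ are exactly the $\kappa(y)$, where $y$ is the exponent of a factorization of size $n$. For given $n$ and $y$, the existence of such a factorization is the solvability in $k$ of a finite system of polynomial equations with integer coefficients. This is decidable. A computable bound on the rank would therefore make $S$ recursive.
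\end{proof}

\begin{Example}
An open convex cone, with the origin added, is generated by its lattice points. So each of the following is a face of the Cohen-Macaulay cone of a normal toric ring, over any algebraically closed field:
\begin{enumerate}
\item the sector $\{(x,y)\mid 0<y<\pi x\}\cup\{0\}$;
\item the cone of positive definite real symmetric $n\times n$ matrices, together with $0$, for any $n\ge2$.
\end{enumerate}
Faces of a closed cone are closed. So these Cohen-Macaulay cones are not closed, and in particular they are not finitely generated.
\end{Example}

\begin{Remark}
The rings constructed here have large dimension and non-isolated singularities. We do not know whether isolated singularities, or rings of one fixed dimension, would suffice. Also, Theorem~\ref{main} concerns the cone itself, which records the modules that exist. It does not classify the faces of the closure.
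\end{Remark}

\end{document}
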